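\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsthm,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\OF{\mathcal{O}}
\def\B{\mathcal{B}}\def\N{\mathcal{N}}\def\PP{\mathcal{P}}\def\RR{\mathcal{R}}
\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\uu{\mathfrak{u}}
\def\s{\mathfrak{s}}\def\fa{\mathfrak{a}}\def\fp{\mathfrak{p}}
\def\Hom{{\rm Hom}}\def\Ad{{\rm Ad}}\def\tr{{\rm tr}}
\def\vol{{\rm vol}}\def\GL{{\rm GL}}\def\eu{{\rm eu}}
\def\pf{\noindent{\it Proof: }}\def\epf{\hfill$\Box$\medskip}

\begin{document}
\title{Test vectors for spherical periods with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a spherical subgroup of a reductive $p$-adic group $G$, either reductive or a Whittaker induction of a reductive one. We prove that every non-zero $H$-period of an irreducible representation of $G$ has a test vector whose level exceeds that of the representation by at most a constant. For reductive $H$ we identify the space of periods with the solutions of a finite linear system on the building of $H$. When matrix coefficients are integrable over $H$, we obtain an exact formula for their integrals and a uniform lower bound. There is no hypothesis on the ramification or on $p$.
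\end{abstract}

\section{Introduction}

\subsection{Where is a test vector?}

Let $F$ be a finite extension of $\mathbb{Q}_p$, with integers $\OF$, maximal ideal $\fp=\varpi\OF$ and residue field of order $q$. We use the same letter for an algebraic group over $F$ and for its group of $F$-points. Let $G\subset\GL_N$ be connected and reductive, and put
$$K(n)=G\cap(1+\varpi^nM_N(\OF)),\qquad n\geq1.$$
An algebraic subgroup $H$ is {\it spherical} if a Borel subgroup of $G_{\overline F}$ has an open orbit on $G/H$. Given a smooth complex representation $V$ of $G$ and a smooth character $\chi$ of $H$, a {\it period} is an element $\ell\in\Hom_H(V,\chi)$. A {\it test vector} for $\ell$ is a vector $v$ with $\ell(v)\neq0$.

Suppose that $V$ is irreducible and unitary, that $\chi$ is unitary, and that the matrix coefficients of $V$ are integrable over $H$. One can then form
$$\PP(v,w)=\int_H\langle hv,w\rangle\chi(h)^{-1}dh
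\qquad\text{and}\qquad J(K')=\sum_u\PP(u,u),$$
where $K'\subset G$ is a compact open subgroup and $u$ runs over an orthonormal basis of $V^{K'}$. These integrals are the local factors in period formulas for central $L$-values. To use such a formula, one has to know where the test vectors are and how large $\PP$ is on them.

The model case is that of trilinear forms. Let $V_1,V_2,V_3$ be irreducible infinite dimensional representations of $\GL_2(F)$ whose central characters have trivial product. Let $H={\rm PGL}_2(F)$ act diagonally on $V=V_1\otimes V_2\otimes V_3$.

\begin{theorem}[Prasad \cite{P,P2}]\label{prasad}
The dimension of $\Hom_H(V,\C)$ is $(1+\epsilon)/2$, where $\epsilon=\pm1$ is the root number of $V_1\otimes V_2\otimes V_3$.
\end{theorem}

Prasad \cite{P} and Gross--Prasad \cite{GP} found the first test vectors among new vectors. Dimitrov and Nyssen \cite{DN} showed that translates of new vectors work in most cases where some $V_i$ is not supercuspidal, and left open the case of three supercuspidal representations. Hu, Michel and Nelson \cite{HMN} bound $\PP$ from below when one of the $V_i$ is unramified. Other test vectors come from types \cite{HN} and from the orbit method \cite{NV}. These constructions need a model of the representation, or a non-degeneracy condition on its parameters.

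Our first result needs neither. Write $K=\GL_2(\OF)$ and $I(n)=1+\left(\begin{smallmatrix}\fp^n&\fp^{n-1}\\ \fp^n&\fp^n\end{smallmatrix}\right)$. Give the image of $K$ in $H$ volume $1$.

\begin{theorem}\label{triple}
Let $n\geq1$ be any integer such that $V_i^{K(n)}\neq0$ for $i=1,2,3$.
\begin{enumerate}[(i)]
\item A non-zero invariant trilinear form has a test vector in $V_1^{K(n)}\otimes V_2^{K(n)}\otimes V_3^{K(n)}$.
\item A linear form on this space extends to an invariant form on $V$ if, and only if, it is $K$-invariant and its restriction to $\bigotimes_iV_i^{I(n)}$ is invariant under $\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$.
\item If the $V_i$ are tempered, then
$$J\bigl(K(n)^3\bigr)-\frac{q+1}{2}\,J\bigl(I(n)^3\bigr)=\frac{1+\epsilon}{2}.$$
\end{enumerate}
\end{theorem}

The purpose of this paper is to show that all three statements are instances of general theorems on spherical subgroups.

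\subsection{The building for $H$}\label{building}

In \cite[\S1.2]{DN}, following Prasad, test vectors are pictured on the tree. In Theorem \ref{triple} the groups $K(n)$ and $I(n)$ belong to a vertex and to an edge of the tree. The stabilizers of these two cells have volumes $1$ and $2/(q+1)$, so the left side of (iii) is an Euler characteristic.

For a connected reductive $H\subset G$, the tree is replaced by the extended Bruhat--Tits building $\B$ of $H$. In section \ref{cells} we subdivide $\B$ into cells. There is a finite set $\RR$ of representatives for the $H$-orbits of cells, and each cell $\sigma$ has a compact open stabilizer $H_\sigma$. To each $\sigma$ and each integer $n\geq1$ we attach a congruence subgroup $K_{\sigma,n}$ {\it of the large group $G$}. It lies between $K(n+c_\sigma)$ and $K(n-c_\sigma)$ for large $n$, with $c_\sigma$ independent of $n$. Moreover $K_{h\sigma,n}=hK_{\sigma,n}h^{-1}$, and $K_{\sigma,n}\subset K_{\tau,n}$ when $\sigma$ is a face of $\tau$.

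\begin{definition}
A {\it system of level $n$} is a family of linear forms $\ell_\sigma$ on the spaces $V^{K_{\sigma,n}}$ such that
\begin{enumerate}[(a)]
\item $\ell_\sigma$ restricts to $\ell_\tau$ whenever $\sigma$ is a face of $\tau$;
\item $\ell_{h\sigma}(hv)=\chi(h)\ell_\sigma(v)$ for all $h\in H$.
\end{enumerate}
\end{definition}

If $V$ is admissible, these are finitely many linear equations in finitely many unknowns.

\subsection{Main results}\label{main}

We work with the following pairs $(H,\chi)$. Fix a non-trivial character $\psi$ of $F$ and a homomorphism ${\rm SL}_2\to G$. Let $\lambda$ be its restriction to the diagonal torus and $\g=\bigoplus\g_i$ the resulting grading of ${\rm Lie}(G)$. We assume that only even $i$ occur. Let $f_+\in\g_2$ and $f\in\g_{-2}$ be the images of the standard nilpotent elements, and put
$$\uu=\bigoplus_{i>0}\g_i,\qquad U=\exp\uu,\qquad t=\lambda(\varpi).$$
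Let $H_0$ be a connected reductive subgroup centralizing ${\rm SL}_2$ and let $\chi_0$ be a smooth character of $H_0$. Set
$$H=H_0U,\qquad \chi(h_0\exp X)=\chi_0(h_0)\,\psi(\tr(fX)).$$
{\it We assume that $H$ is spherical.} We choose the basis of $F^N$ so that $\lambda$ is diagonal. After conjugating ${\rm SL}_2$ by a power of $t$, we also assume that $\psi(\tr(fX))=1$ for $X\in\g\cap M_N(\OF)$.

When ${\rm SL}_2\to G$ is trivial we have $t=1$, and $H=H_0$ is any connected reductive spherical subgroup. This covers symmetric pairs, trilinear forms for all \'etale cubic algebras, and the Gan--Gross--Prasad pairs of corank one. The general case adds Whittaker, Shalika, Ginzburg--Rallis and Bessel periods.

We say that $(V,\chi)$ has {\it level at most $r$} if $V$ is generated by $V^{K(r)}$ and $\chi_0$ is trivial on $H_0\cap K(r)$. For irreducible $V$, the first condition just says that $V^{K(r)}\neq0$.

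In the next three theorems, $c$ is a constant depending only on $G\subset\GL_N$, $H$, $\psi$ and ${\rm SL}_2\to G$. {\it It is independent of $V$, $\chi_0$ and $r$.} We assume that $(V,\chi)$ has level at most $r$ and that $n\geq r+c$.

\begin{theorem}\label{down}
If $n$ is even, every non-zero $\ell\in\Hom_H(V,\chi)$ has a test vector in $t^{-n/2}V^{K(n)}$. If $H$ is reductive, it has one in $V^{K(r+c)}$.
\end{theorem}

This is optimal up to the value of $c$, since below its level an irreducible representation has no non-zero fixed vector at all.

\begin{theorem}\label{up}
If $H$ is reductive, restriction is an isomorphism from $\Hom_H(V,\chi)$ onto the space of systems of level $n$.
\end{theorem}

\begin{theorem}\label{formula}
Suppose that $H$ is reductive, that $\chi$ is unitary, and that $V$ is irreducible and unitary with matrix coefficients integrable over $H$.
\begin{enumerate}[(i)]
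\item Given a period $\ell$, let $w_\sigma\in V^{K_{\sigma,n}}$ represent the restriction of $\ell$ to $V^{K_{\sigma,n}}$. Then
$$\ell=\PP(\cdot,w_\ell),\qquad\text{where}\quad w_\ell=\sum_{\sigma\in\RR}\frac{(-1)^{\dim\sigma}}{\vol(H_\sigma)}\,w_\sigma.$$
\item We have
$$\sum_{\sigma\in\RR}\frac{(-1)^{\dim\sigma}}{\vol(H_\sigma)}\,J(K_{\sigma,n})=\dim\Hom_H(V,\chi).$$
\item If $\PP$ is positive semi-definite, then $w_\ell$ is a test vector for $\ell$ whenever $\ell\neq0$, and
$$J(K(n))\geq\kappa\dim\Hom_H(V,\chi),\qquad\text{where}\quad\kappa^{-1}=\sum_{\sigma\in\RR,\ \dim\sigma\ \rm even}\vol(H_\sigma)^{-1}.$$
\end{enumerate}
\end{theorem}

Integrability and positivity hold for all tempered $V$ when $(G,H)$ is strongly tempered \cite[\S6.2]{SV}. Examples are the trilinear pair, the Gan--Gross--Prasad pairs of corank one, and the reductive models of \cite{WZ}.

\begin{remark}
Two qualitative statements were known in important cases. The space of periods of an irreducible representation is finite dimensional for symmetric pairs \cite{D} and for wavefront spherical varieties \cite{SV}. The form $\PP$ detects the periods of tempered representations for Gan--Gross--Prasad pairs \cite{W,BP}; see also \cite[\S6.4]{SV}. Theorems \ref{down} and \ref{formula} make such statements uniform in the representation.
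\end{remark}

\begin{remark}
The proof of Theorem \ref{down} combines the nilpotence argument of Howe and Harish-Chandra \cite{Ho,HC} with a descent in the style of Moy--Prasad \cite{MP}. The point is that the descent can be carried out inside $H$. The conjugation by $t$ comes from the work of Rodier and M\oe glin--Waldspurger \cite{MW}.

Alternating sums of idempotents over a building are due to Schneider--Stuhler \cite{SS}, Meyer--Solleveld \cite{MS} and Bezrukavnikov--Kazhdan--Varshavsky \cite{BKV}. Section \ref{goingup} adapts their cancellation arguments to the building of a subgroup. For $G=H\times H$, Theorem \ref{formula}(ii) is the formula of Schneider and Stuhler for formal degrees. Sums over the building of $H$ are used for the Steinberg representation in \cite{Bro}.
\end{remark}

\subsection{Application to central values}

The formulas of Ichino \cite{I} and Ichino--Ikeda \cite{II} (the latter conjectural in general) express the squared modulus of a global period as a normalized central $L$-value times local integrals $\PP$. Consider such a formula at a finite place where the local component is tempered and has multiplicity one. Sum it over orthonormal bases of the spaces $V^{K_{\sigma,n}}$, with the weights of Theorem \ref{formula}(ii). The local integral is then replaced by exactly $1$, whatever the ramification. Summing instead over a basis of $V^{K(n)}$ replaces it by a number at least $\kappa$. For triple products this number is at least $1$, at the first level where there are vectors.

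There are two limitations. Outside Theorem \ref{triple}, the constant $c$ depends on $F$ and we do not compute it. Also, for a single unit vector $u$ we only obtain $\PP(u,u)\geq\kappa/\dim V^{K(n)}$. This is weaker than the bound conjectured in \cite{HMN}, and we claim no subconvexity bound.

\subsection{Organization of the paper}

Section \ref{background} contains the facts we need on congruence subgroups and nilpotent elements. Theorem \ref{down} is proved in section \ref{goingdown}, and Theorems \ref{up} and \ref{formula} in section \ref{goingup}. Section \ref{trilinear} returns to trilinear forms.

\section{Background on congruence subgroups and nilpotent elements}\label{background}

\subsection{Lattices}\label{lattices}

The form $\tr(XY)$ is non-degenerate on $\g$, and $\perp$ refers to this form. Let $\N$ be the set of nilpotent elements of $\g$, and put
$$L=\g\cap M_N(\OF),\qquad L^*=\{\xi\in\g\mid\psi(\tr(\xi L))=1\}.$$
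By our normalization $f\in L^*$.

Fix $m_0\geq1$ with the following standard properties. For $m\geq m_0$ the exponential is a bijection $\varpi^mL\to K(m)$. For $m\leq n\leq2m-m_0$ it induces an isomorphism of groups $\varpi^mL/\varpi^nL\simeq K(m)/K(n)$.

\begin{lemma}\label{iwahori}
Let $\mu$ be a cocharacter of $G$. Let $\fa\subset M_N(F)$ be a lattice of topologically nilpotent elements, closed under multiplication and graded by the weights of $\mu$. Then
$$G\cap(1+\fa)=K^+K^0K^-=K^-K^0K^+,$$
where $K^*=G\cap(1+\fa^*)$ and $\fa^+,\fa^0,\fa^-$ are the parts of $\fa$ of positive, zero and negative weight.
\end{lemma}

\pf Block Gaussian elimination gives the factorization inside $1+\fa$. The factors lie in $G$, because the big cell of $G$ attached to $\mu$ is the intersection of $G$ with the big cell of $\GL_N$ \cite[Proposition 2.1.8]{CGP}.\epf

\begin{lemma}[\cite{Ho,HC}]\label{howe}
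There is an integer $b\geq0$ such that $\Ad(G)L^*\subset\N+\varpi^{-b}L^*$.
\end{lemma}

\pf By the Cartan decomposition $G=CA^+C$, with $C$ compact. Here $A^+$ is the part of a maximal split torus on which the positive roots have absolute value at least $1$. Let $\mathfrak n\subset\N$ be the sum of the positive root spaces. The elements of $A^+$ send a bounded set into the sum of $\mathfrak n$ and a fixed bounded set. The elements of $C$ preserve $\N$ and are uniformly bounded.\epf

\subsection{Nilpotent elements orthogonal to $H$}

The next lemma is the only place where sphericity is used. For reductive $H$ its geometric content follows from Knop's work on the moment map \cite{Kn}. We give a direct proof that covers both cases.

\begin{lemma}\label{contract}
If $\xi\in\N\cap(f+\h^\perp)$, then $f$ lies in the $p$-adic closure of $\Ad(H)\xi$.
\end{lemma}

\pf The linear form $X\mapsto\tr(fX)$ on $\h$ is $H$-invariant. Hence $\mathcal A=f+\h^\perp$ is an $H$-stable subset of $f+\g_{\geq0}$. By Kostant's lemma \cite[Lemma 2.1]{GG}, conjugation gives an isomorphism $U\times(f+\ker{\rm ad}f_+)\simeq f+\g_{\geq0}$. It restricts to an $H_0$-equivariant isomorphism
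\begin{equation}\label{slice}
U\times(f+\s)\simeq\mathcal A,\qquad\s=\ker{\rm ad}f_+\cap\h_0^\perp.
\end{equation}
So we may assume that $\xi=f+Y$ with $Y\in\s$.

Kempf's theorem \cite[Corollary 4.3]{Ke} says that if $0$ is in the Zariski closure of the geometric $H_0$-orbit of $Y$, then a cocharacter of $H_0$ defined over $F$ contracts $Y$ to $0$. It therefore suffices to show that $P(Y)=0$ for every $H_0$-invariant polynomial $P$ on $\s$ without constant term. For this we extend scalars to $\C$.

The action $z\cdot X=z^2\Ad(\lambda(z))X$ of $\C^\times$ fixes $f$, commutes with $H_0$ and has positive weights on $\s$. We may assume that $P$ has weight $d>0$. Through (\ref{slice}) we view $P$ as an $H$-invariant polynomial of weight $d$ on $\mathcal A$, and we extend it arbitrarily to a polynomial on $\g$.

Identify $T^*G$ with $G\times\g$. Its Liouville form is $\theta=\tr(Xg^{-1}dg)$ and its symplectic form is $\omega=d\theta$. Choose a Borel subgroup $B$ with $\xi\in\mathfrak b^\perp$, and put
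$$\Lambda=\{(g,X)\mid X\in\mathcal A,\ \Ad(g)X\in\mathfrak b^\perp\}.$$
Since $(1,\xi)\in\Lambda$, it is enough to show that the function $(g,X)\mapsto P(X)$ vanishes on $\Lambda$. We make three observations.

First, $\omega$ vanishes on a dense open subset of $\Lambda$. Indeed, as $H$ is spherical, there are finitely many double cosets $Bg_0H$ \cite{Br,V}. Pull back the part of $\Lambda$ lying over one of them along $(b,h)\mapsto g=bg_0h$. There
$$\theta=\tr\bigl(\Ad(g)X\cdot db\,b^{-1}\bigr)+\tr(Xh^{-1}dh)=\tr(fh^{-1}dh).$$
This form is closed, because $f$ is orthogonal to $[\h,\h]$.

Second, the Hamiltonian vector field $\mathcal X$ of $P$ is tangent to the smooth locus of $\Lambda$. Its flow preserves $\Ad(g)X$, since $P$ is invariant under left translations. Its flow also preserves $G\times\mathcal A$. Indeed, for $Z\in\h$ the Poisson bracket of $P$ with $\tr((X-f)Z)$ is, up to sign, the derivative of $P$ along $[Z,X]$, and this vanishes on $\mathcal A$.

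Third, the action $(g,X)\mapsto(g\lambda(z)^{-1},z\cdot X)$ preserves $\Lambda$. Its generator $\mathcal E$ is thus tangent to the smooth locus too.

On a dense subset of $\Lambda$ we conclude that $d\cdot P=\mathcal E(P)=\pm\,\omega(\mathcal X,\mathcal E)=0$.\epf

\begin{lemma}\label{uniform}
There is an integer $a\geq1$ with the following property. For every element $\xi$ of
$$Z_a=L^*\cap(\N+\varpi^aL^*)\cap(f+\h^\perp+\varpi^aL^*)$$
there is $h\in H$ such that $\Ad(t^{-1}h)$ sends both $\xi$ and $\varpi^aL^*$ into $\varpi^2L^*$.
\end{lemma}

\pf The compact sets $Z_a$ decrease to $Z=L^*\cap\N\cap(f+\h^\perp)$. The lattice $\Ad(t)\varpi^2L^*$ is a neighbourhood of $f$, because $\Ad(t)f=\varpi^{-2}f$. By Lemma \ref{contract}, the lattices $\Ad(h^{-1}t)\varpi^2L^*$ with $h\in H$ cover $Z$. Finitely many of them suffice. For $a$ large, these cover $Z_a$ and each of them contains $\varpi^aL^*$.\epf

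\section{Going down: proof of Theorem \ref{down}}\label{goingdown}

At the cost of adding $m_0$ to $c$, we assume that $r\geq m_0$. Let $\ell\neq0$ be a period. For even $n$ put $\ell_n(v)=\ell(t^{-n/2}v)$. Then $\ell_n\in\Hom_H(V,\chi_n)$, where
\begin{equation}\label{chin}
\chi_n(h_0\exp X)=\chi_0(h_0)\,\psi(\varpi^{-n}\tr(fX)).
\end{equation}
We must show that $\ell_n$ is non-zero on $V^{K(n)}$.

\begin{lemma}\label{start}
This holds for all sufficiently large even $n$.
\end{lemma}

\pf Choose $v$ with $\ell(v)\neq0$, and an even $n\geq m_0$ such that $K(n)$ fixes $v$. Put $K'=t^{-n/2}K(n)t^{n/2}$. By Lemma \ref{iwahori} applied to $\lambda$, the group $K'$ is the product of $K'\cap U$ and a subgroup of $K(n)$. Since $f\in L^*$, formula (\ref{chin}) shows that $\chi$ is trivial on $K'\cap U$. So averaging $v$ over $K'$ does not change $\ell(v)$. The average lies in $t^{-n/2}V^{K(n)}$.\epf

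\begin{lemma}\label{step}
Let $n\geq r+2a+b$ be even. If $\ell_n$ is non-zero on $V^{K(n)}$, then $\ell_{n-2}$ is non-zero on $V^{K(n-2)}$.
\end{lemma}

\pf The finite abelian group $K(n-a)/K(n)$ acts on $V^{K(n)}$. Choose an eigenvector $v$ with $\ell_n(v)\neq0$. There is $\xi\in L^*$ such that
\begin{equation}\label{eigen}
\exp(X)\,v=\psi(\varpi^{-n}\tr(\xi X))\,v\qquad\text{for all }X\in\varpi^{n-a}L.
\end{equation}
We claim that $\xi\in Z_a$.

Since $\lambda$ is diagonal, $L\cap\h=(L\cap\h_0)\oplus(L\cap\uu)$. Compare (\ref{chin}) with (\ref{eigen}) on each summand, using $n-a\geq r$ and $f\perp\h_0$. This gives $\psi(\tr((\xi-f)Y))=1$ for all $Y\in\h\cap\varpi^{-a}L$. By duality $\xi\in f+\h^\perp+\varpi^aL^*$.

Next, $V$ is spanned by the translates of $V^{K(r)}$. The projector onto the character (\ref{eigen}) of $K(n-a)$ is therefore non-zero on $gV^{K(r)}$ for some $g\in G$. So this character is trivial on $K(n-a)\cap gK(r)g^{-1}$. In particular $\psi(\tr(\xi Y))=1$ for all $Y\in\varpi^{-a}L\cap\varpi^{r-n}\Ad(g)L$. By duality and Lemma \ref{howe},
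$$\xi\in\varpi^aL^*+\varpi^{n-r}\Ad(g)L^*\subset\N+\varpi^aL^*.$$
This proves the claim.

Take $h$ as in Lemma \ref{uniform} and put $y=t^{-1}h$. The inclusion $\Ad(y)\varpi^aL^*\subset\varpi^2L^*$ is dual to $\Ad(y^{-1})\varpi^{n-2}L\subset\varpi^{n-a}L$. For $X\in\varpi^{n-2}L$, equation (\ref{eigen}) then gives
$$\exp(X)\,yv=\psi\bigl(\varpi^{-n}\tr(\Ad(y)\xi\cdot X)\bigr)\,yv=yv,$$
because $\Ad(y)\xi\in\varpi^2L^*$. Thus $yv\in V^{K(n-2)}$. Finally
$$\ell_{n-2}(yv)=\ell_n(hv)=\chi_n(h)\,\ell_n(v)\neq0.$$\epf

Theorem \ref{down} follows from the two lemmas by descending induction on $n$. For its last sentence, increase $c$ by one to take care of parity.\epf

\section{Going up: proofs of Theorems \ref{up} and \ref{formula}}\label{goingup}

In this section $H$ is connected and reductive.

\subsection{Cells and their congruence subgroups}\label{cells}

Adding a trivial summand to $F^N$ does not change the groups $K(n)$. So we may assume that $H$ acts faithfully by conjugation on $M=M_N(F)$.

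By Landvogt's theorem \cite[Theorem 2.2.1]{L}, there is an $H$-equivariant map from $\B$ to the space of norms on $F^N$. It sends the apartment $A$ of any maximal split torus $S\subset H$ affinely into the apartment of a split torus containing $S$. Let $\nu_x$ be the valuation on $M$ given by the operator norm at $x\in\B$, normalized by $\nu_x(\varpi)=1$. Then
$$\nu_x(XY)\geq\nu_x(X)+\nu_x(Y),\qquad\nu_{hx}(hXh^{-1})=\nu_x(X).$$
Let $M=\bigoplus M_\alpha$ be the weight decomposition under $S$. For $x,y\in A$ and $X_\alpha\in M_\alpha$,
\begin{equation}\label{val}
\nu_x\Bigl(\sum X_\alpha\Bigr)=\min_\alpha\nu_x(X_\alpha),\qquad\nu_y(X_\alpha)=\nu_x(X_\alpha)+\alpha(y-x).
\end{equation}
The set of weights is stable under $\alpha\mapsto-\alpha$, contains the roots of $H$, and spans $X^*(S)\otimes\R$.

Cut $A$ by its walls and by the hyperplanes $\{x\mid\nu_x(X)\in\mathbb Z\}$, for $0\neq X\in M_\alpha$ and $\alpha\neq0$. This arrangement is locally finite. Its faces are bounded, relatively open convex polytopes, and we call them {\it cells}. Any two apartments are conjugate by an element of $H$ fixing their intersection pointwise. So the cells form a locally finite $H$-stable subdivision of $\B$. There are finitely many orbits, because $S$ acts cocompactly on $A$. The stabilizers are compact and open.

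Fix $n\geq1$ and put
$$\fa_x=\{X\in M\mid\nu_x(X)>n\},\qquad K_x=K_{x,n}=G\cap(1+\fa_x).$$
Let $e_x$ be the operator of averaging over $K_x$. By (\ref{val}) these objects depend only on the cell $\sigma$ containing $x$, so we also index them by $\sigma$. If $\sigma$ is a face of $\tau$, then $\fa_\sigma\subset\fa_\tau$. For fixed $x$, the valuation $\nu_x$ differs from the standard one by a bounded amount. This gives the properties announced in section \ref{building}.

\begin{lemma}\label{convex}
If $z$ lies on the segment $[x,y]$, then $\fa_z\subset\fa_x+\fa_y$ and $K_z\subset K_xK_y$.
\end{lemma}

\pf Work in an apartment containing $x$ and $y$. Choose a cocharacter $\mu$ of $S$ such that $\alpha(\mu)$ and $\alpha(y-x)$ have the same sign ($+$, $0$ or $-$) for every weight $\alpha$. By (\ref{val}) we have $\fa_z^-+\fa_z^0\subset\fa_x$ and $\fa_z^+\subset\fa_y$. Now apply Lemma \ref{iwahori}.\epf

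\subsection{Cancellation towards a base point}\label{cancel}

Let $(\ell_\sigma)$ be a system of level $n$ and let $v\in V$. We use the following consequence of condition (a).
\begin{equation}\label{constant}
\text{If $e_xv$ is constant as $x$ runs over an interval in $\B$, then so is $\ell_x(e_xv)$.}
\end{equation}
Indeed, of two consecutive cells met by the interval, one is a face of the other.

Fix $o\in\B$. For a cell $\tau$, let $Q_\tau$ be the set of $x\in\B$ such that $(1-\varepsilon)x+\varepsilon o\in\tau$ for all small $\varepsilon>0$. The sets $Q_\tau\subset\overline\tau$ form a partition of $\B$.

Suppose that $Q_\tau$ is not empty, and work in an apartment containing $\tau$ and $o$. Then the affine span of $\tau$ contains $o$. In this span, $\tau$ is defined by finitely many inequalities $\phi>0$, where each $\phi=0$ is a hyperplane of the arrangement meeting $\overline\tau$. The set $Q_\tau$ is defined there by
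\begin{equation}\label{halfopen}
\phi\geq0\ \text{ if }\phi(o)>0,\qquad\phi>0\ \text{ if }\phi(o)\leq0.
\end{equation}
So $Q_\tau$ is a union of faces of $\tau$. Put
$$D_\tau(v)=\sum_{\sigma\subset Q_\tau}(-1)^{\dim\sigma}\,\ell_\sigma(e_\sigma v).$$

Let $\eu$ denote the Euler characteristic with compact supports of a semi-algebraic set. It is additive, and equals $(-1)^{\dim\sigma}$ on a cell $\sigma$. It equals $1$ on a compact convex set and $0$ on a half-open interval. It also vanishes on any set which maps semi-algebraically to another with all non-empty fibres half-open intervals.

\begin{lemma}\label{reproduce}
Let $v\in V^{K_o}$. Then $D_\tau(v)=\ell_o(v)$ if $o\in\tau$, and $D_\tau(v)=0$ otherwise.
\end{lemma}

\pf For $\sigma\subset Q_\tau$, Lemma \ref{convex} gives $K_\sigma\subset K_\tau\subset K_\sigma K_o$. Hence $e_\sigma v=e_\tau v$, and
$$D_\tau(v)=\eu(Q_\tau)\,\ell_\tau(e_\tau v).$$
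If $o\in\tau$, then $Q_\tau=\overline\tau$ and $e_\tau v=v$. Otherwise $o\notin Q_\tau$. A ray from $o$ that meets $Q_\tau$ meets $\tau$ in an open interval $(s_1,s_2)$, and meets $Q_\tau$ in $(s_1,s_2]$. Hence $\eu(Q_\tau)=0$.\epf

\begin{lemma}\label{finite}
For every $v\in V$, we have $D_\tau(v)=0$ for all but finitely many $\tau$.
\end{lemma}

\pf Choose $k\geq0$ such that $K_{o,n+k}$ fixes $v$. Let $\tau$ be far from $o$, with $Q_\tau$ non-empty, and work in an apartment containing both.

The kernels of the non-zero weights cut $X_*(S)\otimes\R$ into finitely many closed rational cones. Fix cocharacters generating each of them. For a point $x_1\in\tau$, write $x_1-o=\sum s_i\mu_i$, where $s_i\geq0$ and the $\mu_i$ generate one of these cones. Let $\mu$ be the generator with the largest coefficient $s$. Each weight has a weak constant sign on the cone, so $|\alpha(x_1-o)|\geq s|\alpha(\mu)|$. The number $s$ tends to infinity with the distance from $o$ to $\tau$, and cells have bounded diameter. So, apart from finitely many $\tau$,
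\begin{equation}\label{far}
\alpha(x-o)>k\qquad\text{for all $x\in\overline\tau$ and all weights $\alpha$ with $\alpha(\mu)>0$.}
\end{equation}

For $x\in Q_\tau$, write $K_x=K_x^+K_x^0K_x^-$ with respect to $\mu$. By (\ref{val}) and (\ref{far}):
\begin{itemize}
\item $K_x^-\subset K_{o,n+k}$, so $K_x^-$ fixes $v$.
\item $K_x^+=K_\tau^+$. Indeed, if $X\in M_\alpha$ and $\alpha(\mu)>0$, then $\nu_x(X)$ decreases as $x$ moves towards $o$. A small move therefore does not affect the condition $\nu_x(X)>n$.
\item $K_x^0$ depends only on $x$ modulo $\R\mu$.
\end{itemize}
Hence $e_xv$ is constant on the intersection of $Q_\tau$ with any line parallel to $\mu$. By (\ref{constant}), so is $\ell_x(e_xv)$.

We claim that each non-empty such intersection is a half-open interval. Let $\phi=0$ be a hyperplane of the arrangement meeting $\overline\tau$, scaled so that the linear part of $\phi$ is a weight $\alpha$. If $\alpha(\mu)\neq0$, then by (\ref{far}) the number $\phi(o)$ is non-zero and has the sign of $-\alpha(\mu)$. In particular the hyperplanes containing $\tau$, which all contain $o$, are parallel to $\mu$. On a line $s\mapsto x+s\mu$ with $x\in Q_\tau$, the inequalities (\ref{halfopen}) that bound $s$ from below are strict, and those that bound it from above are weak. Since $\tau$ is bounded, the claim follows.

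Thus each level set of $x\mapsto\ell_x(e_xv)$ on $Q_\tau$ is a union of cells with $\eu=0$. So $D_\tau(v)=0$.\epf

\subsection{Proof of Theorem \ref{up}}

Fix $o_1\in\B$. By Theorem \ref{down} we can enlarge $c$ so that, for $n\geq r+c$,
\begin{equation}\label{inj}
\text{a period which vanishes on $V^{K_{o_1,n}}$ is zero.}
\end{equation}
This proves injectivity.

Let $(\ell_\sigma)$ be a system of level $n$. By Lemma \ref{finite}, each base point $o$ gives a linear form $\ell^o=\sum_\tau D_\tau$ on $V$. We show that it does not depend on $o$. Consider the sets
$$\Sigma_m=\{x\in\B\mid\fa_x\subset\varpi^{-m}M_N(\OF)\}.$$
They exhaust $\B$, and each is a union of closed cells. They are convex by Lemma \ref{convex}. They are bounded by (\ref{val}), since $\alpha(x-o)$ is large for some weight $\alpha$ when $x$ is far from $o$. If $o\in\Sigma_m$, it follows that $\Sigma_m$ is the disjoint union of the $Q_\tau$ with $\tau\subset\Sigma_m$. Hence, for $m$ large,
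$$\ell^o(v)=\sum_{\sigma\subset\Sigma_m}(-1)^{\dim\sigma}\,\ell_\sigma(e_\sigma v).$$
The right side does not involve $o$, so we may write $\ell=\ell^o$.

Condition (b) gives $\ell^{ho}(hv)=\chi(h)\ell^o(v)$, so $\ell$ is a period. Lemma \ref{reproduce}, applied with $o\in\sigma$, shows that $\ell$ restricts to $\ell_\sigma$ for every $\sigma$.\epf

\subsection{Proof of Theorem \ref{formula}}

Let $\ell$ be a period, so that $\ell(e_\sigma v)=\langle v,w_\sigma\rangle$ for all $v\in V$. For $h\in H$ we have
$$\ell(e_{h\sigma}v)=\ell(he_\sigma h^{-1}v)=\chi(h)\langle h^{-1}v,w_\sigma\rangle.$$
The sum of these numbers over $h\in H/H_\sigma$ converges absolutely and equals $\PP(v,w_\sigma)/\vol(H_\sigma)$. Therefore
$$\PP(v,w_\ell)=\sum_{\sigma\subset\B}(-1)^{\dim\sigma}\,\ell(e_\sigma v),$$
and the series converges absolutely. Take $v\in V^{K_{o_1}}$ and group the terms according to the sets $Q_\tau$ for the base point $o_1$. By Lemma \ref{reproduce} the sum is $\ell(v)$. So the periods $\ell$ and $\PP(\cdot,w_\ell)$ agree on $V^{K_{o_1}}$, and (i) follows from (\ref{inj}).

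By (\ref{inj}) and admissibility, $\Hom_H(V,\chi)$ is finite dimensional. By (i) its identity map is
$$\ell\longmapsto\sum_{\sigma\in\RR}\frac{(-1)^{\dim\sigma}}{\vol(H_\sigma)}\sum_u\ell(u)\,\PP(\cdot,u),$$
where $u$ runs over an orthonormal basis of $V^{K_\sigma}$. The map $\ell\mapsto\ell(u)\PP(\cdot,u)$ has trace $\PP(u,u)$. Taking traces gives (ii).

Suppose now that $\PP$ is positive semi-definite. If $\ell=\PP(\cdot,w_\ell)$ is non-zero, then $\ell(w_\ell)=\PP(w_\ell,w_\ell)>0$ by the Cauchy--Schwarz inequality. Choose $c'$, independent of $n$, such that $K(n+c')\subset K_{\sigma,n}$ for all $\sigma\in\RR$. Then $0\leq J(K_{\sigma,n})\leq J(K(n+c'))$. Dropping the cells of odd dimension from (ii) gives
$$J(K(n+c'))\geq\kappa\dim\Hom_H(V,\chi).$$
Replacing $c$ by $c+c'$ proves (iii).\epf

\section{The case of trilinear forms}\label{trilinear}

We prove Theorem \ref{triple}. Here the descent can be done with no loss in the level.

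\subsection{Going down}

We use \cite[12.9]{BH}: a stratum contained in an irreducible representation of $\GL_2(F)$ is not fundamental if its normalized level exceeds that of the representation. Each $V_i$ has normalized level at most $n-1$.

Let $m>n$, and suppose that an invariant form $\ell$ is non-zero on $\bigotimes V_i^{K(m)}$. Choose a test vector $v_1\otimes v_2\otimes v_3$ with each $v_i$ an eigenvector of $K(m-1)/K(m)\simeq M_2(\OF/\fp)$. Under the trace pairing, the three characters correspond to matrices $\xi_i\in M_2(\OF/\fp)$. They are nilpotent, because $m-1>n-1$. Their sum is zero, because $\ell$ is invariant.

If $\xi_1=\left(\begin{smallmatrix}0&x\\0&0\end{smallmatrix}\right)$ with $x\neq0$, then $\det(\xi_1+\xi_2)=0$ forces the lower left entry of $\xi_2$ to vanish. So after translating by an element of $K$, all three $\xi_i$ are strictly upper triangular. Hence $\ell$ is non-zero on $\bigotimes V_i^{I'}$, where
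$$I'=1+\begin{pmatrix}\fp^{m-1}&\fp^{m-1}\\ \fp^{m}&\fp^{m-1}\end{pmatrix}.$$

The quotient $I(m-1)/I'$ is the product of an upper and a lower copy of $\OF/\fp$. Choose a new test vector which is a tensor product of eigenvectors for this quotient. The corresponding strata have normalized level $m-\frac32>n-1$, so they are not fundamental. This means that each of the three characters is trivial on at least one of the two copies. Moreover the product of the three characters is trivial.

If one character is non-trivial on the upper copy, then at least two are. Then at most one is non-trivial on the lower copy, and so none is. In all cases, one of the two copies fixes all three vectors. Together with $I'$, this copy generates $K(m-1)$ or its conjugate by ${\rm diag}(\varpi^{-1},1)$. By invariance, $\ell$ is non-zero on $\bigotimes V_i^{K(m-1)}$. Descending induction on $m$ proves (i).

\subsection{Going up}

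Attach the conjugates of $K(n)^3$ to the vertices of the tree, and those of $I(n)^3$ to its edges. Let $o$ be a vertex, $\sigma$ a vertex at distance $j\geq1$ from $o$, and $\tau$ the edge leading from $\sigma$ towards $o$. After conjugation, the factors of $K_o$ are equal to $K(n)$, and those of $K_\sigma$ and $K_\tau$ are respectively
$$1+\begin{pmatrix}\fp^n&\fp^{n-j}\\ \fp^{n+j}&\fp^n\end{pmatrix}
\qquad\text{and}\qquad
1+\begin{pmatrix}\fp^n&\fp^{n-j}\\ \fp^{n+j-1}&\fp^n\end{pmatrix}.$$
So $e_\sigma v=e_\tau v$ whenever $K(n+j-1)^3$ fixes $v$. The non-empty sets of the partition in section \ref{cancel} are now $\{o\}$ and the sets $\tau\cup\sigma$. Hence Lemmas \ref{reproduce} and \ref{finite} hold on the tree, for every vertex $o$.

The proofs of Theorems \ref{up} and \ref{formula}(i),(ii) now apply to $H={\rm PGL}_2(F)$, with part (i) in place of (\ref{inj}) and balls in place of the sets $\Sigma_m$. The group $H$ is transitive on vertices and on oriented edges. The stabilizer of the standard edge is generated by the Iwahori subgroup and $\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$, and has volume $2/(q+1)$. Systems are therefore exactly the forms described in (ii). Products of three tempered matrix coefficients are integrable over $H$, so (iii) follows from Theorems \ref{formula}(ii) and \ref{prasad}.\epf

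\begin{remark}
Suppose that one of the three tempered representations has no $I(n)$-fixed vector, as happens for a minimal supercuspidal representation of conductor $2n$. Then $J(K(n)^3)$ is exactly $(1+\epsilon)/2$.
\end{remark}

\end{document}
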